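\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}{\bar\rho}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\pp}[1]{\smallskip\noindent\underline{#1.}}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\begin{document}

\title[Rotating compressible fluids with arbitrary anisotropy]{Weak solutions and quasi-geostrophic asymptotics for rotating compressible fluids with arbitrary anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic Navier--Stokes equations in a slab, with rotation, gravity, no-slip boundary conditions and anisotropic viscosity. First, we construct global finite-energy weak solutions for every constant elliptic viscosity tensor and every adiabatic exponent $\gamma>3/2$. Neither the data nor the anisotropy need be small. The key point is that the oscillations of the pressure are square integrable, although the pressure itself is not known to be. Second, we let the Rossby, Mach and Froude numbers, all equal to $\ep$, tend to zero. We bound the relative entropy with respect to a quasi-geostrophic flow with Ekman layers by a multiple of its initial value plus $\ep^2$, uniformly for all times. The power $\ep^2$ is optimal. We also prove weak convergence for arbitrary ill-prepared data of bounded energy. For $\gamma>3/2$ and the usual pressure laws, this removes the existence hypothesis from a theorem of Bocchi, Fanelli and Prange, which gives an error of order $\ep$ on bounded time intervals.
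\end{abstract}

\maketitle

\section{Introduction}

In the slab $\Omega=\R^2\times(0,1)$ we consider the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho u)=0,\\
&\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\frac1\ep e_3\times\rho u+\frac1{\ep^2}\nabla P(\rho)+\mc Lu=\frac1{\ep^2}\rho\nabla G,\\
&u|_{\partial\Omega}=0.
\end{aligned}\right.
\end{equation}
Here $G=-x_3$, the pressure $P(\rho)$ grows like $\rho^\gamma$, and
\begin{equation}\label{Lame}
\mc Lu=-\mu\Delta_hu-\ep\partial_3^2u-\lambda\nabla\nabla\cdot u,\qquad \mu,\lambda>0.
\end{equation}
Bocchi, Fanelli and Prange \cite{BFP} showed that, for $\gamma\ge3/2$ and well-prepared data, weak solutions of \eqref{NS} stay close to a quasi-geostrophic flow corrected by Ekman layers. They had to assume that such solutions exist, because the known existence theories do not cover \eqref{Lame}.

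We have two aims. The first is to prove that the solutions exist (Theorem \ref{th:ex}). The second is to describe the limit $\ep\to0$, with the optimal rate for well-prepared data (Theorem \ref{th:rate}) and with no preparation at all (Theorem \ref{th:ill}).

\subsection{The physical regime}
System \eqref{NS} models large-scale geophysical flows, in which turbulence mixes momentum much more efficiently in the horizontal directions than in the vertical one. Gravity is as strong as the pressure force, so the density at rest depends on the height. Rotation makes the bulk flow two-dimensional. This flow is brought to rest at the walls through Ekman layers of thickness $\ep$, which damp it at leading order.

\subsection{Earlier work and the obstacles}

\pp{Existence} For isotropic viscosity, global weak solutions were constructed by Lions \cite{Lions} for $\gamma\ge9/5$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{F,FNP} for $\gamma>3/2$. The recent preprints \cite{HPZ,LZ} lower this threshold, again for isotropic stresses. These proofs use a pointwise relation between the oscillations of $\nabla\cdot u$ and those of $P(\rho)$. With anisotropy the relation involves the nonlocal operator
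\begin{equation}\label{S}
\mc S=-\nabla\cdot\mc L^{-1}\nabla,
\end{equation}
and the monotonicity of $P$ no longer gives a sign.

Bresch and Jabin \cite{BJ} obtained weak solutions on the torus when $\gamma>2+\sqrt{10}/2$ and the anisotropy is small compared with the total viscosity. Bresch and Burtea treated arbitrary anisotropy for the quasi-stationary Stokes system \cite{BB1}, and the stationary Navier--Stokes system for $\gamma>3$ under a smallness condition \cite{BB2}. Their argument needs $P(\rho)\in L^2$, which is not available for \eqref{NS}. Small data are treated in \cite{BB3}, and local strong solutions in \cite{BFP}. The solutions of \cite{KNT} solve the equations in the generalized, dissipative sense.

\pp{Asymptotics} For incompressible fluids, Ekman layers with general data are analyzed in \cite{M,CDGG,SR}. For rotating compressible fluids, the results \cite{FGN,FGGN} on ill-prepared data use slip conditions, so that no layer forms. Without rotation, ill-prepared data with no-slip conditions are studied in \cite{MSWZ}. Compressible Ekman layers were treated in \cite{BDG} for $\gamma=2$ without gravity, and in \cite{BFP} for $\gamma\ge3/2$ with gravity. Both works concern well-prepared data.

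\subsection{New results and ideas}

\pp{Global weak solutions: Theorem \ref{th:ex}} We allow any constant elliptic viscosity tensor, any finite-energy data and any $\gamma>3/2$. The effective flux identity is used twice. A first form, without $\mc S$, shows that the variance of the pressure under the Young measure of the densities is integrable. This is a variant of Feireisl's bound on the oscillation defect \cite{F}; see also \cite{LZ} for a formulation of that bound with Young measures. It puts the oscillating part of the pressure in $L^2$. A second form of the identity then exploits the positivity of $\mc S$ on $L^2$.

The idea of following the defect of the internal energy, rather than that of $\rho\log\rho$, is due to Bresch and Burtea \cite{BB1,BB2}. We conclude with a logarithmic cut-off, related in spirit to the weights of \cite{BJ}.

\pp{Optimal stability estimate: Theorem \ref{th:rate}} The error term in \cite[Theorem 2]{BFP} is $C(t)\ep$. We replace it by $C\ep^2$, with $C$ independent of time, for the same pressure laws and the same regularity of the limit flow. The exponent $2$ cannot be improved for any nonzero limit flow. As in \cite{BDG,BFP}, we use relative entropy and Hardy's inequality, and we borrow the anisotropic Sobolev inequality from \cite{BFP}. The gain comes from an ansatz that solves the mass equation up to $O(\ep^2)$ also inside the layers.

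\pp{Ill-prepared data: Theorem \ref{th:ill}} The same limit equation holds for all data of bounded energy. Following Saint-Raymond \cite{SR}, we put the boundary layers in the test functions. The fast waves are removed by compensated compactness, as in \cite{GSR,FGGN}, through an identity adapted to vertical stratification.

Two limitations remain. We do not prove existence at the endpoint $\gamma=3/2$, and for ill-prepared data we prove only weak convergence.

\subsection{Plan}
Section \ref{s:ex} contains the existence theory and Section \ref{s:as} the asymptotic analysis. The proofs in the two sections are independent.

\subsection{Notation and definitions}
We write $x=(x_h,x_3)$, $v^\perp=(-v_2,v_1)$, $\nabla_h^\perp=(-\partial_2,\partial_1)$ and $\av f=\int_0^1f\,dx_3$. The norm of $L^p$ is $\|\cdot\|_p$. The bilinear form of $\mc L$ on $H^1_0$ is $\mc A(v,w)$, and $\mc A(w)=\mc A(w,w)$.

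\pp{Pressure law} As in \cite{BFP}, we assume that $P\in C([0,\infty))\cap C^3((0,\infty))$ and
\begin{equation}\label{P1}
P(0)=0,\qquad P'>0\ \text{ on }(0,\infty),\qquad \lim_{s\to\infty}s^{1-\gamma}P'(s)=a>0.
\end{equation}
In Section \ref{s:ex} only, we also assume
\begin{equation}\label{P2}
s|P''(s)|\le CP'(s)\qquad\text{for all }s>0.
\end{equation}
This holds for $as^\gamma$, and for finite sums of positive powers with positive coefficients. We set $H(s)=s\int_1^sP(z)z^{-2}dz$, so that $sH''=P'$, and
\[
E(s,r)=H(s)-H(r)-H'(r)(s-r),\qquad \Pi(s,r)=P(s)-P(r)-P'(r)(s-r).
\]
We fix a static state, that is, a function $\br(x_3)>0$ on $[0,1]$ with $H'(\br)-G$ constant.

\pp{Weak solutions} The relative entropy is
\[
\mc E(\rho,u\,|\,R,U)=\int_\Omega\Big(\frac12\rho|u-U|^2+\frac1{\ep^2}E(\rho,R)\Big)dx,
\]
and the energy is $\mc E(\rho,u\,|\,\br,0)$. Let $(\rho_{in},u_{in})$ have finite energy, with $\rho_{in}\geq0$. A \emph{global finite-energy weak solution} is a pair $\rho\ge0$, $u\in L^2_{loc}([0,\infty);H^1_0(\Omega))$ with the following properties. The mass equation and its initial condition hold against test functions in $C_c^\infty([0,\infty)\times\overline\Omega)$. The momentum equation and its initial condition hold against test functions in $C_c^\infty([0,\infty)\times\Omega)$. Finally, for almost every $t>0$,
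\begin{equation}\label{energy}
\mc E(\rho,u\,|\,\br,0)(t)+\int_0^t\mc A(u)\le\mc E(\rho_{in},u_{in}\,|\,\br,0).
\end{equation}

\section{Global weak solutions for an arbitrary anisotropic viscous stress tensor}\label{s:ex}

In this section $\mc Lu=-\nabla\cdot(\mathbb A\nabla u)$, where $\mathbb A$ is any constant symmetric linear map on $3\times3$ matrices such that, for some $c>0$,
\begin{equation}\label{ell}
\mathbb A(v\otimes\xi):(v\otimes\xi)\ge c|v|^2|\xi|^2\qquad\text{for all }v,\xi\in\R^3.
\end{equation}
The operator \eqref{Lame} is of this form for all $\mu,\ep>0$ and $\lambda\ge0$. By Plancherel's theorem, $\mc A(w)\ge c\|\nabla w\|_2^2$ on $H^1_0$.

\begin{theorem}\label{th:ex}
Assume \eqref{P1} with $\gamma>3/2$, \eqref{P2} and \eqref{ell}. For every $\ep>0$ and all initial data of finite energy, system \eqref{NS} has a global finite-energy weak solution. The mass equation also holds in the renormalized sense.
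\end{theorem}

Since $\ep$ is fixed here, we absorb the factor $\ep^{-2}$ into $P$ and $G$. We first prove a compactness result, and then apply it twice to a standard approximation scheme.

\subsection{The compactness statement}
Let $O$ be either $\Omega$ or a smooth bounded domain. Fix $T>0$, and put $O_T=(0,T)\times O$ and $X=(-\infty,T)\times\R^3$. Densities and velocities are extended by zero outside $O$. For $t<0$ the density is extended by its initial value and the velocity by zero. A transport equation on $X$ thus contains its initial and boundary conditions.

Let $\mc B$ be the set of smooth functions $b$ on $[0,\infty)$ with $b''\in C_c^\infty((0,\infty))$. We consider a sequence $\rho_n\ge0$, $u_n$, $m_n=\rho_nu_n$ with the following properties.
\begin{itemize}
\item[(A1)] $u_n$ is bounded in $L^2(0,T;H^1_0(O))$, $\sqrt{\rho_n}u_n$ is bounded in $L^\infty_tL^2_x$, and $\int_{|x|<L}\rho_n^\gamma\,dx\le CL^2$ for $L\ge1$ and almost every $t$. The initial densities converge in $L^1_{loc}(\R^3)$.
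\item[(A2)] For every $b\in\mc B$ we have, on $X$,
\begin{equation}\label{ren}
\partial_tb(\rho_n)+\nabla\cdot(b(\rho_n)u_n)+\big(\rho_nb'(\rho_n)-b(\rho_n)\big)\nabla\cdot u_n=\nabla\cdot(b'(\rho_n)j_n)-b''(\rho_n)d_n,
\end{equation}
where $j_n\to0$ in $L^2(X)$ and $d_n\ge0$ is bounded in $L^1(X)$. If $\gamma<3$, then $j_n=0$ and $d_n=0$.
\item[(A3)] On each compact subset of $O_T$, for $n$ large,
\[
\partial_tm_n+\nabla\cdot(m_n\otimes u_n)+\mc Lu_n+\nabla P(\rho_n)=f_n+h_n-\nabla\pi_n.
\]
For some $q>1$, the sequences $P(\rho_n)$ and $f_n$ are bounded in $L^q_{loc}(O_T)$ and $\pi_n\to0$ in $L^q_{loc}(O_T)$. Moreover $h_n\to0$ in $L^1_{loc}(O_T)$.
\end{itemize}
A pair is called \emph{renormalized} if it satisfies \eqref{ren} with zero right-hand side for all $b\in\mc B$.

\begin{proposition}\label{p:comp}
Assume \eqref{P1} with $\gamma>3/2$, \eqref{P2}, \eqref{ell} and {\rm(A1)--(A3)}. Along a subsequence, $\rho_n\to\rho$ strongly in $L^1_{loc}(X)$ and $u_n\wto u$ in $L^2_tH^1_0$. Moreover $m_n\to\rho u$ and $m_n\otimes u_n\to\rho u\otimes u$ in distributions, and $(\rho,u)$ is renormalized.
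\end{proposition}

We extract subsequences without further mention. Let $\rho,u,m$ be the weak limits, and let $\nu=\nu_{t,x}$ be the Young measure of $(\rho_n)$. It is a Dirac mass almost everywhere outside $O_T$. We write
\[
[f]=\int f\,d\nu,\qquad \Var f=\frac12\iint|f(s)-f(s')|^2\,d\nu(s)\,d\nu(s').
\]

Let $b\in\mc B$ and $\psi\in C_c^\infty(O)$. By the equations, $t\mapsto\int b(\rho_n)\psi$ and $t\mapsto\int m_n\psi$ are bounded in $BV_{loc}(0,T)$. Helly's theorem gives, locally in $O$,
\begin{equation}\label{slice}
b(\rho_n(t))\wto[b](t),\qquad m_n(t)\wto m(t)\qquad\text{for almost every }t.
\end{equation}
These sequences are bounded in $L^\infty_tL^{p_0}_{loc}$, where $p_0=2\gamma/(\gamma+1)>6/5$. Hence they converge strongly in $L^2_tH^{-1}_{loc}$. It follows that
\[
b(\rho_n)u_n\wto[b]u,\qquad m=\rho u,\qquad m_n\otimes u_n\wto\rho u\otimes u.
\]
We decrease $q>1$ so that $1/q\ge1/p_0+1/6$. Then $m_n\otimes u_n$ is bounded in $L^q_{loc}(X)$.

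We shall use the following consequence of the commutator lemma of DiPerna and Lions \cite{DL}. Suppose that $f_i\in L^2_{loc}(X)$ and $\partial_tf_i+\nabla\cdot(f_iu)=g_i\in L^1_{loc}(X)$. Let $\Psi$ be $C^1$, with bounded gradient, on a closed convex set containing the values of $f=(f_i)$. Then
\begin{equation}\label{DL}
\partial_t\Psi(f)+\nabla\cdot(\Psi(f)u)=\sum_i\partial_i\Psi(f)g_i+\Big(\Psi(f)-\sum_if_i\partial_i\Psi(f)\Big)\nabla\cdot u.
\end{equation}
If the equation for $f_1$ holds only with $\le$, and $\partial_1\Psi\ge0$, the same regularization gives \eqref{DL} with $\le$.

\subsection{A family of effective flux identities}
The next lemma extends the identity of Lions and Feireisl. We include the proof because we need general multipliers, and nonlinear $b$ in the presence of the term $d_n$.

\begin{lemma}\label{l:flux}
Let $K=(K_1,K_2,K_3)$ be Fourier multipliers whose symbols are smooth away from $0$ and homogeneous of degree $-1$. Let $\varphi\in C_c^\infty(O_T)$, and let $b\in C([0,\infty))$ be constant near infinity. Put
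\[
B_n=\varphi(b(\rho_n)-[b]),\qquad w_n=\varphi(u_n-u),\qquad p_n=\varphi(P(\rho_n)-[P]).
\]
Then $\iint B_n\,K\cdot(\mc Lw_n+\nabla p_n)\,dx\,dt\to0$.
\end{lemma}

\begin{proof}
Set $M_n=\varphi m_n$, $z_n=K\cdot M_n$, $\mc R_j=\partial_jK$ and
\[
F_n=K\cdot\big(\mc L(\varphi u_n)+\nabla(\varphi P(\rho_n))\big).
\]
Denote the weak limits by $M,z,F$. The sequence $F_n$ is bounded in $L^q$, so by uniform approximation we may assume $b\in\mc B$. With $b_n=b(\rho_n)$, it suffices to show that $\iint\varphi b_nF_n\to\iint\varphi[b]F$.

Multiply the momentum equation by $\varphi$ and apply $K\cdot$. This gives
\begin{equation}\label{Fn}
F_n=K\cdot g_n+\sum_j[u_n^j,\mc R_j]\cdot M_n-(\partial_t+u_n\cdot\nabla)z_n+o(1)\qquad\text{in }L^1_{loc}.
\end{equation}
Here $g_n$ collects $\varphi f_n$ and the terms containing derivatives of $\varphi$. It is bounded in $L^q$ and has fixed compact support. The limit of the momentum equation gives the same identity for the weak limits. We test the three terms of \eqref{Fn} against $\varphi b_n$.

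\pp{Step 1: the source} By \eqref{slice}, $K^*(\varphi b_n)$ converges strongly in $L^p_{loc}$ for every finite $p$. The first term therefore passes to the limit.

\pp{Step 2: the commutator} Its contribution is $\sum_j\iint u_n^jY_n^j$, where
\[
Y_n^j=\varphi b_n\,\mc R_j\cdot M_n-M_n\cdot\mc R_j^*(\varphi b_n).
\]
These functions have fixed compact support and are bounded in $L^\infty_tL^p_x$ for some $p>6/5$. For $\psi\in C_c^\infty(\R^3)$ we have $\int\psi Y_n^j=\int\varphi b_n[\psi,\mc R_j]\cdot M_n$, and $[\psi,\mc R_j]$ maps $L^{p_0}$ to $W^{1,p_0}$. By \eqref{slice}, for almost every $t$, $Y_n^j(t)$ converges weakly to the same expression formed with $[b]$ and $M$. So $Y_n^j$ converges strongly in $L^2_tH^{-1}$, and this term passes to the limit.

\pp{Step 3: the material derivative} Since $b_nu_n\wto[b]u$ in $L^2_tL^6_x$, we have
\[
\iint\varphi b_n(\partial_t+u_n\cdot\nabla)z\to\iint\varphi[b](\partial_t+u\cdot\nabla)z.
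\]
It remains to treat $y_n=z_n-z$. By \eqref{slice} and the local compactness of $K$, $y_n\to0$ locally in measure. By \eqref{Fn}, $(\partial_t+u_n\cdot\nabla)y_n$ is locally equi-integrable. We use a truncation, in the manner of \cite{BM}. For $\sigma>0$ let $y_n^\sigma=\max(-\sigma,\min(y_n,\sigma))$. The two facts just stated give
\[
\iint\varphi b_n(\partial_t+u_n\cdot\nabla)(y_n-y_n^\sigma)\to0.
\]
Now test \eqref{ren} against $\varphi y_n^\sigma$. This is justified by mollification, because $y_n^\sigma$ is bounded, $\partial_ty_n^\sigma\in L^1_{loc}$ and $\nabla y_n^\sigma\in L^\infty_tL^{p_0}_x$. If $j_n\ne0$, then $\gamma\ge3$, so $M_n$ and $\nabla y_n$ are also bounded in $L^2_{t,x}$. We obtain
\[
\Big|\iint\varphi b_n(\partial_t+u_n\cdot\nabla)y_n^\sigma\Big|\le C\sigma+C\|j_n\|_2.
\]
Let $n\to\infty$ and then $\sigma\to0$.
\end{proof}

\subsection{The variance of the pressure}
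For integers $k>P(1)$ set
\[
b_k=\min(P,k),\qquad V=\Var P,\qquad V_k=\Var b_k,\qquad W_k=\Var(P-b_k).
\]
Let $\mc C_k$ be the weak $L^2$ limit of $(b_k(\rho_n)-[b_k])\nabla\cdot u_n$. The following lemma is the central step.

\begin{lemma}\label{l:var}
We have $V\in L^1(X)$, and $V_k\to V$, $W_k\to0$ in $L^1(X)$. There are $c,C>0$, depending only on $\mathbb A$, such that
\begin{equation}\label{sign}
\mc C_k\ge cV_k-CW_k\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
All these functions vanish outside $O_T$. Let $B_n^k$ be the function $B_n$ of Lemma \ref{l:flux} for $b=b_k$. Norms in this proof are taken in space and time. Note that $\|B_n^k\|_2^2\to\iint\varphi^2V_k$.

\pp{Step 1: integrability} Take $0\le\varphi\le1$ and $K\cdot v=\Delta^{-1}\nabla\cdot v$. Lemma \ref{l:flux} gives
\[
\iint B_n^kp_n=\iint B_n^k\,\mc R(\nabla w_n)+o(1),
\]
where $\mc R$ is a multiplier of order zero. In $\nabla w_n$, the term $(u_n-u)\otimes\nabla\varphi$ is bounded in $L^2_tH^1$. It does not contribute, since $B_n^k\to0$ in $L^2_tH^{-1}$. The term $\varphi\nabla(u_n-u)$ is bounded in $L^2$ independently of $\varphi$. Therefore
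\[
\iint\varphi^2\big([b_kP]-[b_k][P]\big)\le C\Big(\iint\varphi^2V_k\Big)^{1/2},
\]
with $C$ independent of $k$ and $\varphi$. On the other hand,
\[
[b_kP]-[b_k][P]=\frac12\iint(b_k(s)-b_k(s'))(P(s)-P(s'))\,d\nu(s)\,d\nu(s')\ge V_k.
\]
Hence $\iint\varphi^2V_k\le C^2$. Since $V_k\uparrow V$, we get $V\in L^1$.

The increments of $P-b_k$ are bounded by those of $P$ and tend to zero. So $W_k\le V$, and $W_k\to0$ wherever $V<\infty$. Thus $W_k\to0$ in $L^1$. The same comparison of increments gives $\Var(b_l-b_k)\le W_k$ for $l\ge k$.

\pp{Step 2: the sign} Now take $K\cdot v=\nabla\cdot\mc L^{-1}v$. The term with $\nabla\varphi$ disappears as before, and Lemma \ref{l:flux} gives
\[
\iint\varphi^2\mc C_k=\lim_n\iint B_n^k\,\mc Sp_n.
\]
The operator $\mc S$ of \eqref{S} has symbol $\xi\cdot L(\xi)^{-1}\xi$, where $L(\xi)$ is the symbol of $\mc L$. By \eqref{ell}, this symbol lies between two positive constants. Consequently, for $l\ge k$,
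\[
\iint B_n^k\,\mc SB_n^l=\iint B_n^k\,\mc SB_n^k+\iint B_n^k\,\mc S(B_n^l-B_n^k)\ge c\|B_n^k\|_2^2-C\|B_n^l-B_n^k\|_2^2.
\]
The lower limit in $n$ is therefore at least $\iint\varphi^2(cV_k-CW_k)$, whatever the value of $l$.

Fix $1<q_1<q$. By (A3), $\limsup_n\|p_n-B_n^l\|_{q_1}\to0$ as $l\to\infty$. The operator $\mc S$ is bounded on $L^{q_1}$. For fixed $k$, the functions $B_n^k$ are uniformly bounded and have fixed compact support. Letting $l\to\infty$, we find
\[
\iint\varphi^2\mc C_k\ge\iint\varphi^2(cV_k-CW_k).
\]
Since $\varphi$ is arbitrary, \eqref{sign} follows.
\end{proof}

We next compare $V$ with the defect of internal energy,
\[
D=[H]-H(\rho)\ge0.
\]

\begin{lemma}\label{l:alg}
Let $\Sigma=[\,|P-P(\rho)|^2]$. Almost everywhere,
\[
\Sigma+D^2\le C(1+V),\qquad \rho D\,\one_{\{\rho\ge1\}}\le CV,\qquad |[P]-P(\rho)|\le CD.
\]
\end{lemma}

\begin{proof}
If $\rho=0$, then $\nu=\delta_0$ and there is nothing to prove. Otherwise $D=[E(\cdot,\rho)]$ and $[P]-P(\rho)=[\Pi(\cdot,\rho)]$. Assumption \eqref{P2} says that $|P''|\le CH''$, so $|\Pi|\le CE$. This is the third inequality.

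By \eqref{P1}, $|P(s)-P(s')|$ is comparable to $\max(s,s')^{\gamma-1}|s-s'|$ when $\max(s,s')\ge1/2$. We claim that
\[
|P(s)-P(\rho)|\le C\int|P(s)-P(s')|\,d\nu(s')\qquad\text{if }\max(s,\rho)\ge1.
\]
For $s\ge\rho$, the integral is at least $cs^{\gamma-1}(s-\rho)$ by Jensen's inequality. For $s<\rho$, restrict it to $s'\ge(s+\rho)/2$. There the integrand is at least $c\rho^{\gamma-1}(s'-s)$, and the integral of $s'-s$ over this set is at least $(\rho-s)/2$. This proves the claim. Squaring and integrating in $s$ gives $\Sigma\le CV$ if $\rho\ge1$, and $\Sigma\le C(1+V)$ if $\rho<1$.

For $\rho\ge1$ we have
\[
E(s,\rho)\le C\max(s,\rho)^{\gamma-2}(s-\rho)^2\le C\min\big\{|P(s)-P(\rho)|,\ \rho^{-\gamma}|P(s)-P(\rho)|^2\big\}.
\]
The first bound follows from Taylor's formula if $s\ge\rho/2$, and from $E(s,\rho)\le E(0,\rho)=P(\rho)$ otherwise. Hence $D^2+\rho^\gamma D\le CV$ when $\rho\geq1$. For $\rho<1$, the bound $|H|\le C(1+P)$ gives $D\le C(1+\Sigma^{1/2})$.
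\end{proof}

\subsection{Strong convergence of the density}

\begin{proof}[Proof of Proposition \ref{p:comp}]
Fix a concave $T_1\in\mc B$, equal to $s$ on $[0,1]$ and constant near infinity. Put $T_j(s)=jT_1(s/j)$. Then
\begin{equation}\label{Tj}
0\le T_j(s)-sT_j'(s)\le T_j(s)\one_{\{s\ge j\}}\le Cj\one_{\{s\ge j\}}.
\end{equation}

\pp{Step 1: the limit is renormalized} The pair $(\rho,u)$ solves the mass equation on $X$. If $\gamma\ge3$, we conclude by \eqref{DL}. If $\gamma<3$, we follow \cite{F}. It suffices to consider $b\in\mc B$ constant on some interval $[M,\infty)$. By (A2),
\[
\partial_t[T_j]+\nabla\cdot([T_j]u)=S_j,
\]
where $S_j$ is the weak $L^2$ limit of $(T_j(\rho_n)-\rho_nT_j'(\rho_n))\nabla\cdot u_n$.

Let $Y_j$ be the intersection of $\{[T_j]\le M\}$ with a fixed bounded set. For $j>2M$, Markov's inequality gives $\nu(\{s\le2M\})\ge1/2$ on $Y_j$. Hence $V\ge\frac12\nu(\{s\ge j\})(P(j)-P(2M))^2$ there. By \eqref{Tj}, for large $j$,
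\[
\iint_{Y_j}|S_j|\le Cj\Big(\iint_{Y_j}\nu(\{s\ge j\})\Big)^{1/2}\le Cj^{1-\gamma}\|V\|_1^{1/2}.
\]
Thus $b'([T_j])S_j\to0$ in $L^1_{loc}$. Apply \eqref{DL} to $b([T_j])$ and let $j\to\infty$. Since $[T_j]\to\rho$, we obtain the renormalized equation.

\pp{Step 2: an inequality for the defect} Let $H_k(s)=s\int_1^sb_k(z)z^{-2}dz$, so that $sH_k'-H_k=b_k$. Approximate $b_k$ uniformly by smooth nondecreasing functions that are constant near $0$ and near infinity. The same formula then gives convex functions in $\mc B$, which converge to $H_k$ with error $o(1)(1+s)$. For these functions the last term of \eqref{ren} is nonpositive. Letting $n\to\infty$ and then removing the approximation, we get
\[
\partial_t[H_k]+\nabla\cdot([H_k]u)+[b_k]\nabla\cdot u+\mc C_k\le0\qquad\text{on }X.
\]
Subtract the renormalized equation for $H_k(\rho)$ and use \eqref{sign}. With $D_k=[H_k]-H_k(\rho)$,
\[
\partial_tD_k+\nabla\cdot(D_ku)+\big([b_k]-b_k(\rho)\big)\nabla\cdot u+cV_k\le CW_k.
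\]
Both $H_k$ and $H-H_k$ are convex, so $0\le D_k\le D$, and $D_k\to D$ pointwise. Also $|[b_k]-b_k(\rho)|\le\Sigma^{1/2}$. By Lemmas \ref{l:var} and \ref{l:alg}, $D$ and $\Sigma^{1/2}$ belong to $L^2_{loc}(X)$. Dominated convergence and Lemma \ref{l:alg} now give
\[
\partial_tD+\nabla\cdot(Du)\le CD|\nabla\cdot u|-cV.
\]
By Lemma \ref{l:alg} again, the right-hand side is nonpositive where $\rho>C_1(1+|\nabla\cdot u|)$, if $C_1$ is large. Therefore
\begin{equation}\label{defect}
\partial_tD+\nabla\cdot(Du)\le\alpha D,\qquad \alpha=C|\nabla\cdot u|\,\one_{\{\rho\le C_1(1+|\nabla\cdot u|)\}}.
\end{equation}
Observe that $\rho\alpha\in L^1_{loc}(X)$, although $\rho$ need not be square integrable.

\pp{Step 3: the defect vanishes} Let $\Phi\in C^\infty([0,\infty))$ be nondecreasing, equal to $0$ near $0$ and to $1$ near infinity. Put $\tau_j=j^{-1}+T_j(\rho)$. By Step 1 and \eqref{Tj},
\[
|\partial_t\tau_j+\nabla\cdot(\tau_ju)|\le\big(j^{-1}+\tau_j\one_{\{\rho\ge j\}}\big)|\nabla\cdot u|.
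\]
The function $\Psi(D,\tau)=\tau\Phi(D/\tau)$ is homogeneous of degree one and nondecreasing in $D$. Its gradient is bounded, and $|\partial_\tau\Psi|\le C_\Phi\min(1,D/\tau)$. By \eqref{DL} and \eqref{defect}, $\Psi_j=\Psi(D,\tau_j)$ satisfies
\[
\partial_t\Psi_j+\nabla\cdot(\Psi_ju)\le\|z\Phi'(z)\|_\infty(\rho+j^{-1})\alpha+C_\Phi\big(j^{-1}+D\one_{\{\rho\ge j\}}\big)|\nabla\cdot u|.
\]
Let $j\to\infty$. The last term tends to zero in $L^1_{loc}$. Then let $\Phi\to\one_{(0,\infty)}$ pointwise, with $\|z\Phi'\|_\infty\to0$; this is achieved by slowly varying functions of $\log z$. We find that $w=\rho\one_{\{D>0\}}$ satisfies
\[
\partial_tw+\nabla\cdot(wu)\le0\ \text{ on }X,\qquad w=0\ \text{ for }t<0.
\]
Test against a spatial cut-off at scale $L$. By (A1), for almost every $t$,
\[
\int_{|x|<L}w(t)\le\frac CL\int_0^T\!\!\int_{L<|x|<2L}\rho|u|\le C\int_0^T\|\sqrt\rho\,u\|_{L^2(|x|>L)}\,dt.
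\]
The right-hand side tends to zero as $L\to\infty$. So $w=0$, and $D=0$ almost everywhere. Since $H$ is strictly convex, $\nu$ is a Dirac mass. Hence $\rho_n\to\rho$ in $L^1_{loc}(X)$.
\end{proof}

\subsection{Construction of the solutions}
We use the scheme of \cite{FNP}. Let $O\Subset\Omega$ be a smooth domain. Put $\Gamma=\gamma+12$, $P_\delta=P+\delta s^\Gamma$, $H_\delta=H+\delta s^\Gamma/(\Gamma-1)$ and $f=\rho\nabla G-\ep^{-1}e_3\times\rho u$. Consider
\begin{equation}\label{appr}
\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho u)=\eta\Delta\rho,\\
&\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\mc Lu+\nabla P_\delta(\rho)=f-\eta(\nabla\rho\cdot\nabla)u,
\end{aligned}\right.
\end{equation}
with $u=0$ on $\partial O$ and, if $\eta>0$, a Neumann condition for $\rho$. The initial density is smooth, positive and constant near $\partial O$. The initial velocity is in $C_c^\infty(O)$. We need two standard facts.
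\begin{itemize}
\item[(a)] For $\delta,\eta,T>0$ there is a weak solution on $(0,T)$ with $\rho\ge0$, with $\partial_t\rho,\nabla^2\rho\in L^r(O_T)$ for some $r>1$, and with
\[
\Big[\int_O\tfrac12\rho|u|^2+H_\delta(\rho)\Big]_0^t+\int_0^t\mc A(u)\le\int_0^t\!\!\int_O\rho u\cdot\nabla G
\]
for almost every $t$. The energy, the dissipation, $\sqrt\eta\,\|\nabla\rho\|_{L^2(O_T)}$ and the local $L^{\Gamma+1}$ norms of $\rho$ are bounded independently of $\eta\leq1$.
\item[(b)] There is $\theta>0$ such that renormalized finite-energy solutions with $\eta=0$ satisfy
\[
\iint_Y(\rho^{\gamma+\theta}+\delta\rho^{\Gamma+\theta})\le C_Y\qquad\text{for }Y\Subset O_T.
\]
The constant depends on bounds for the energy and the dissipation in a fixed neighbourhood of $Y$, but not otherwise on $\delta$ or $O$.
\end{itemize}

These facts are proved in \cite[Sections 2--4]{FNP} and \cite[Chapter 7]{NS}, where the stress is isotropic. Their proofs do not use isotropy. Solutions in (a) are obtained by solving the parabolic equation for $\rho$ and a Galerkin system for $u$. The viscous term enters only as a bounded coercive form on $H^1_0$, and it passes to the weak limit by linearity. Compactness of $\rho$ at this stage comes from $\eta\Delta\rho$. The pressure is used only through its growth and the convexity of $H_\delta$. The Coriolis force is linear in $\rho u$ and does no work. The density bounds follow from the test function $\varphi\nabla\Delta^{-1}(\varphi\rho^\theta)$, with $\theta=1$ in (a) and $0<\theta<\min(1/2,\,2\gamma/3-1)$ in (b). There the viscous term is estimated by the Cauchy--Schwarz inequality.

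\begin{proof}[Proof of Theorem \ref{th:ex}]
First let $\eta\to0$. The law $P_\delta$ satisfies \eqref{P1} and \eqref{P2} with exponent $\Gamma>3$. By (a), conditions (A1)--(A3) hold with
\[
j_n=\eta_n\one_{O_T}\nabla\rho_n,\qquad d_n=\eta_n\one_{O_T}|\nabla\rho_n|^2,\qquad h_n=-\eta_n(\nabla\rho_n\cdot\nabla)u_n,\qquad\pi_n=0.
\]
Proposition \ref{p:comp} gives a renormalized solution of \eqref{appr} with $\eta=0$. The energy inequality is preserved by lower semicontinuity. Mass is conserved, the work of gravity equals $[\int\rho G]_0^t$, and $H'(\br)-G$ is constant. Hence
\begin{equation}\label{endelta}
\Big[\int_O\tfrac12\rho|u|^2+E(\rho,\br)+\tfrac{\delta}{\Gamma-1}\rho^\Gamma\Big]_0^t+\int_0^t\mc A(u)\le0.
\end{equation}

Next take smooth domains $O_n\Subset\Omega$ increasing to $\Omega$. Choose smooth data as above with
\[
\|\rho^n_{in}-\rho_{in}\|_{L^\gamma(O_n)}+\big\|\sqrt{\rho_{in}^n}\,u_{in}^n-\sqrt{\rho_{in}}\,u_{in}\big\|_{L^2(O_n)}\to0,
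\]
so fast that the two energies on $O_n$ differ by at most $1/n$. Then choose $\delta_n\to0$ with $\delta_n\int_{O_n}(\rho_{in}^n)^\Gamma\to0$. Let $(\rho_n,u_n)$ be the corresponding solutions on $(0,n)\times O_n$, extended by zero.

By \eqref{endelta} and (b), they satisfy (A1)--(A3) on $O=\Omega$ for every $T$. Here $j_n$, $d_n$ and $h_n$ vanish, and $\pi_n=\delta_n\rho_n^\Gamma\to0$ in $L^{1+\theta/\Gamma}_{loc}$. Proposition \ref{p:comp} and a diagonal extraction identify the limit of every term. The momentum fluxes are bounded in $L^2_tL^1_{loc}$ up to $t=0$, so the initial momentum is preserved. Finally, \eqref{energy} follows from \eqref{endelta} by lower semicontinuity.
\end{proof}

\section{Asymptotic analysis with stratification and Ekman layers}\label{s:as}

From now on $\mc L$ is given by \eqref{Lame}, with $\mu,\lambda>0$ fixed, so that
\[
\mc A(w)=\mu\|\nabla_hw\|_2^2+\ep\|\partial_3w\|_2^2+\lambda\|\nabla\cdot w\|_2^2.
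\]
We assume only \eqref{P1}, with $\gamma\ge3/2$. We consider global finite-energy weak solutions whose initial energy is at most $E_0$, independently of $\ep$. Theorem \ref{th:ex} provides them when $\gamma>3/2$ and \eqref{P2} holds. Constants do not depend on $\ep$.

\subsection{The approximate solution}

\subsubsection{The limit equation}
Put
\[
\beta=\br/P'(\br),\qquad k_j=\sqrt{\br(j)/2}\quad(j=0,1),\qquad \kappa=k_0+k_1.
\]
The damped quasi-geostrophic equation derived in \cite{BFP} is
\begin{equation}\label{QG}
\partial_t\big(\av\beta Q-\av\br\Delta_hQ\big)-\av\br\nabla_h^\perp Q\cdot\nabla_h\Delta_hQ+\mu\Delta_h^2Q-\kappa\Delta_hQ=0.
\end{equation}
We recall two facts from \cite[Section 3.1]{BFP}. For $Q_{in}\in H^1(\R^2)$ there is a unique solution with $Q\in L^\infty_tH^1$ and $\nabla_hQ\in L^2_tH^1$. If $Q_{in}\in H^5$, then
\[
Q\in L^\infty(\R_+;H^5),\qquad N:=\|\nabla_hQ\|_{H^5}\in L^2(\R_+).
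\]
We set $u_0=\nabla_h^\perp Q$, $F_1=\partial_tu_0+u_0\cdot\nabla_hu_0$ and $F_2=\Delta_hu_0$.

\begin{lemma}\label{l:Q}
If $Q_{in}\in H^5$, the function
\[
\Lambda=N^2+\|\nabla_h^2Q\|_\infty+\|\partial_tQ\|_\infty+\|\nabla_h^3Q\|_{H^{11/3}}
\]
belongs to $L^1(\R_+)$. Moreover, for $j=1,2$,
\begin{gather*}
\|\partial_tQ\|_{H^3}+\|F_j\|_{H^2}\le C,\qquad \|\partial_tQ\|_{H^4}+\|F_j\|_{H^3}\le CN,\\
\|\partial_tu_0\|_{H^{11/3}}+\|F_j\|_{H^{11/3}}+\|\partial_t^2Q\|_{H^{8/3}}+\|\partial_tF_j\|_{H^{5/3}}\le C\Lambda.
\end{gather*}
\end{lemma}

\begin{proof}
Equation \eqref{QG} has the form $\partial_tQ+\sigma(D_h)Q=\mc N$. The symbol $\sigma(\xi)$ is comparable to $|\xi|^2$, and $\mc N$ is a bounded multiplier applied to $u_0\otimes u_0$. Thus $\|\mc N\|_{H^5}\le CN^2$, which is integrable in time. Duhamel's formula gives, for the homogeneous dyadic blocks,
\[
\|\dot\Delta_lQ\|_{L^1(\R_+;L^2)}\le C2^{-2l}(1+2^l)^{-5},\qquad l\in\mathbb Z.
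\]
By Bernstein's inequality, $\Lambda\le CN^2+C\sum_l2^{3l}(1+2^l)^{11/3}\|\dot\Delta_lQ\|_2$. Hence $\Lambda\in L^1$. The other bounds follow from the equation and its time derivative, using $\|\mc N\|_{H^4}\le C\min(1,N)$ and $\|\partial_t\mc N\|_{H^3}\le CN^2$.
\end{proof}

\subsubsection{The Ekman profile}
We let complex numbers act on horizontal vectors by $iv=v^\perp$. Scalar products remain the real ones. Let $\chi\in C_c^\infty([0,1/2))$ equal $1$ near $0$, and set
\[
\theta(x_3)=\chi(x_3)e^{-(1+i)k_0x_3/\ep}+\chi(1-x_3)e^{-(1+i)k_1(1-x_3)/\ep}.
\]
Let $d=\min(x_3,1-x_3)$ and $\omega=e^{-c_0d/\ep}$, where $c_0=\frac12\min(k_0,k_1)$. Then $\theta=1$ on $\partial\Omega$, and a direct computation gives
\begin{equation}\label{ek}
|\theta|+\ep|\theta'|\le C\omega,\qquad|\ep^2\theta''-i\br\theta|\le C\ep\omega,\qquad\av{\br\theta}=\ep\kappa(1-i)+O(\ep^2).
\end{equation}
The approximation that appears in Theorem \ref{th:rate} is
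\begin{equation}\label{app}
\rho_{app}=\br+\ep\beta Q,\qquad u_{app}=\big((1-\theta)u_0,\,0\big).
\end{equation}
Up to exponentially small terms, it is the leading part of the ansatz of \cite{BFP}.

\subsubsection{The correctors}
We write $\|f\|_*=\sup_{x_3}\|f(\cdot,x_3)\|_{(L^2\cap L^6)(\R^2)}$. For small $\ep$, define $R$ by
\[
H'(R)=H'(\br)+\ep Q.
\]
Then $|R-\rho_{app}|\le C\ep^2Q^2$.

\begin{lemma}\label{l:ans}
Let $Q_{in}\in H^5$. There is a field $U=u_{app}+\ep V$, with $V=0$ on $\partial\Omega$, such that
\begin{gather}
\|V\|_*\le C,\qquad\|\nabla_hV\|_2+\ep^{1/2}\|\partial_3V\|_2+\ep^{-1}\|\nabla\cdot U\|_2\le CN,\label{U1}\\
|\nabla_hU|+|\partial_3U_3|\le C\Lambda,\qquad|\partial_3U_h|\le C\Lambda+C\omega/\ep.\label{U2}
\end{gather}
The function $g=\partial_tR+\nabla\cdot(RU)$ satisfies $\|g\|_{L^2\cap L^\infty}\le C\ep^2\Lambda$. Finally,
\begin{equation}\label{U3}
\mc X:=R\Big(\partial_tU+U\cdot\nabla U+\frac{e_3\times U+\nabla Q}\ep\Big)=X_0+\omega X_1+\ep X_2,
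\end{equation}
where $X_0=(\mu\Delta_hu_0-\ep^{-1}i\br\theta u_0,\,0)$, $\|X_1\|_*\le CN$ and $\|X_2\|_*\le C\Lambda$.
\end{lemma}

\begin{proof}
Let $F=\br F_1-\mu F_2$, and let $\vartheta\in C_c^\infty((0,1))$ have integral one. Define
\[
RV_h=(1-\theta)iF+\vartheta(x_3/\ep)Y,\qquad Y=\frac{\av{R\theta}-\ep\kappa(1-i)}{\ep^2}\,u_0+\frac{\av{i\theta F}}\ep.
\]
The choice of $Y$ gives $\av{RU_h}=\av Ru_0+\ep i\av F-\ep\kappa(1-i)u_0$. Since $R$ is a function of $x_3$ and $Q$, we have $\nabla_h\cdot(Ru_0)=0$. Therefore, by \eqref{QG},
\[
\nabla_h\cdot\av{RU_h}=-\ep\nabla_h^\perp\cdot\av F-\ep\kappa\Delta_hQ=-\ep\av\beta\partial_tQ.
\]
Now set
\[
g=\av{\partial_tR}-\ep\av\beta\partial_tQ,\qquad \ep RV_3=-\int_0^{x_3}\big(\partial_tR-g+\nabla_h\cdot(RU_h)\big)\,dx_3'.
\]
Then $V$ vanishes on both walls and $\partial_tR+\nabla\cdot(RU)=g$. Since $\partial_tR=\ep\partial_tQ/H''(R)$ and $\beta=1/H''(\br)$, we have $|g|\le C\ep^2|Q||\partial_tQ|$. This gives the bound on $g$.

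By \eqref{ek} and $\av\omega\le C\ep$, the field $V$ has the following structure. The component $V_h$ is a linear combination of $u_0,F_1,F_2$, and the coefficient of $u_0$ is supported in $x_3\le\ep$. The component $V_3$ is a linear combination of
\[
\partial_tQ,\qquad \nabla_hu_0,\qquad \nabla_hF_j,\qquad \nabla_hQ\otimes u_0,\qquad \nabla_hQ\otimes F_j.
\]
All coefficients are functions $c(\ep,x_3,Q)$ with $|c|+|\partial_Qc|\le C$ and $|\partial_3c|\le C(1+\omega/\ep)$. Lemma \ref{l:Q} and the embeddings $H^{2/3}(\R^2)\subset L^6$ and $H^{5/3}(\R^2)\subset L^\infty$ now give
\[
\|V\|_*+|V_h|\le C,\qquad |V|+\|V\|_*+\|\nabla_hV\|_*+\Big\|\frac{\partial_3V}{1+\omega/\ep}\Big\|_*\le CN,\qquad|\nabla_hV|+\|\partial_tV\|_*\le C\Lambda,
\]
as well as \eqref{U2}. The bound on $\nabla\cdot U$ follows from $R\nabla\cdot U=g-\partial_tR-U\cdot\nabla R$. This proves \eqref{U1}.

For \eqref{U3}, write $O(\cdot)$ for bounds in the norm $\|\cdot\|_*$. Since $iu_0+\nabla_hQ=0$,
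\[
\ep^{-1}R(iU_h+\nabla_hQ)=-\ep^{-1}i\br\theta u_0-F+\omega\,O(N).
\]
We also have $U_3\partial_3u_{app}=\omega\,O(N)$, because $U_3=\ep V_3$. Hence
\[
R(\partial_tU+U\cdot\nabla U)=(\br F_1,0)+\omega\,O(N)+\ep\,O(\Lambda).
\]
Adding the two expansions gives \eqref{U3}.
\end{proof}

\subsection{Uniform bounds}
Let $M=4\max\br$ and $I=[\frac12\min\br,M/2]$. We write $f_{ess}=f\one_{\{\rho\le M\}}$ and $f_{res}=f\one_{\{\rho>M\}}$. For $r\in I$ and $s\ge0$, the function $E(s,r)$ is comparable to $(s-r)^2(1+s)^{\gamma-2}$. For $r,r'\in I$ we therefore have
\begin{equation}\label{coer}
\begin{gathered}
(\rho-r)_{ess}^2+\rho_{res}^\gamma+|\Pi(\rho,r)|\le CE(\rho,r),\\
E(\rho,r')\le CE(\rho,r)+C|r-r'|^2.
\end{gathered}
\end{equation}
In particular, \eqref{energy} gives, for almost every $t$,
\begin{equation}\label{res}
\|(\rho-\br)_{ess}\|_2\le C\ep,\qquad\|\rho_{res}\|_p\le C\ep^{2/p}\quad(1\le p\le3/2).
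\end{equation}
By H\"older's inequality it follows that
\begin{equation}\label{star}
\int\rho|f|^2\le C\|f\|_*^2,\qquad\int\rho\,\omega|f|^2\le C\ep\|f\|_*^2.
\end{equation}

\begin{lemma}\label{l:unif}
For $w\in H^1_0(\Omega)$ and almost every $t$,
\begin{gather}
\|w_3/d\|_2+\|w_3\|_6+\ep^{1/2}\|w/d\|_2+\ep^{1/6}\|w\|_6\le C\mc A(w)^{1/2},\label{w1}\\
\int\rho\,\omega|w|^2\le C\ep\mc A(w),\qquad\int|\rho-\br||w|^2\le C\ep^{1/2}\mc A(w),\label{w2}\\
\frac1\ep\int\rho\,\omega|w_3||w|\le C\ep^{1/6}\mc A(w).\label{w3}
\end{gather}
If $r$ takes values in $I$ and $\mathsf e:=\ep^{-2}\int E(\rho,r)\le C$, then
\begin{equation}\label{w4}
\int|\rho-r|\,(1+\omega/\ep)\,|w|\le C\big(\ep\,\mathsf e\,\mc A(w)\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\nabla w_3\|_2^2\le C\mc A(w)$, because $\partial_3w_3=\nabla\cdot w-\nabla_h\cdot w_h$. Then \eqref{w1} follows from Hardy's inequality and the anisotropic Sobolev inequality $\|w\|_6\le C\|\nabla_hw\|_2^{2/3}\|\partial_3w\|_2^{1/3}$.

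For the other bounds we split into essential and residual parts and use $\omega\le C\min(\ep/d,\ep^2/d^2)$. The residual parts in \eqref{w2} are at most $C\ep^{4/3}\|w\|_6^2$. The essential parts are at most $C\ep^2\|w/d\|_2^2$ and $C\ep\|w\|_2^{1/2}\|w\|_6^{3/2}$ respectively. The left-hand side of \eqref{w3} is at most
\[
C\ep\|w_3/d\|_2\|w/d\|_2+C\ep^{1/3}\|w_3\|_6\|w\|_6.
\]
By \eqref{coer}, the left-hand side of \eqref{w4} is at most
\[
C\ep\,\mathsf e^{1/2}\|w/d\|_2+C\ep^{-1}(\ep^2\mathsf e)^{5/6}\|w\|_6.
\]
In each case we conclude by \eqref{w1}.
\end{proof}

\subsection{The optimal stability estimate}
Let $\mc E_{app}(t)=\mc E(\rho,u\,|\,\rho_{app},u_{app})(t)$, with the ansatz \eqref{app}. The value $\mc E_{app}(0)$ is computed from the initial data.

\begin{theorem}\label{th:rate}
Let $\gamma\ge3/2$, $Q_{in}\in H^5(\R^2)$ and $E_0>0$. There are $C,\ep_0>0$ such that, for $\ep\le\ep_0$, every global finite-energy weak solution with initial energy at most $E_0$ satisfies
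\begin{multline*}
\operatorname*{ess\,sup}_{t>0}\mc E_{app}(t)+\int_0^\infty\Big(\mu\|\nabla_h(u-u_{app})\|_2^2+\ep\|\partial_3(u-u_{app})\|_2^2+\lambda\|\nabla\cdot u\|_2^2\Big)dt\\
\le C\big(\mc E_{app}(0)+\ep^2\big).
\end{multline*}
Conversely, if $Q_{in}\ne0$, then for every $T>0$ and every family of such solutions,
\[
\liminf_{\ep\to0}\ \ep^{-2}\int_0^T\mc E_{app}\,dt>0.
\]
\end{theorem}

As in \cite{BFP}, the initial error is measured against an ansatz containing the Ekman layers. The datum $u_{in}=(\nabla_h^\perp Q_{in},0)$, which lacks them, has an initial error of order $\ep$.

\begin{proof}
Let $(R,U)$ be as in Lemma \ref{l:ans}. Put $w=u-U$ and $\mc E=\mc E(\rho,u\,|\,R,U)$. By \eqref{U1}, \eqref{coer} and \eqref{star}, $\mc E$ is bounded, and $\mc E+\ep^2$ is comparable to $\mc E_{app}+\ep^2$. By \eqref{U1}, the dissipation in the statement is at most $2\mc A(w)+C\ep^2N^2$. It is thus enough to estimate $\mc E$ and $\mc A(w)$.

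\pp{Step 1: the relative entropy inequality} As in \cite{FJN}, test the momentum equation against $U$, test the mass equation against $|U|^2/2$ and $H'(R)-H'(\br)=\ep Q$, and combine with \eqref{energy}. These test functions are admissible by density. Indeed, $U$ vanishes on $\partial\Omega$, $\partial_tU\in L^1_t(L^2\cap L^6)$ and $\nabla U\in L^1_tL^\infty\cap L^2_tL^2$ on bounded time intervals. For almost every $t$ we obtain
\[
\mc E(t)+\int_0^t\mc A(w)\le\mc E(0)-\int_0^t(I_1+I_2+I_3),
\]
where
\begin{gather*}
I_1=\int\rho\,(w\cdot\nabla U)\cdot w,\qquad I_2=\frac1{\ep^2}\int\Big(\Pi(\rho,R)\nabla\cdot U+(\rho-R)H''(R)g\Big),\\
I_3=\int\frac\rho R\,\mc X\cdot w+\mc A(U,w).
\end{gather*}

\pp{Step 2: the terms $I_1$ and $I_2$} By \eqref{U2} and \eqref{w3},
\[
|I_1|\le C\Lambda\mc E+C\ep^{1/6}\mc A(w).
\]
By \eqref{coer}, $\|(\rho-R)_{ess}\|_2\le C\ep\mc E^{1/2}$ and $\|(\rho-R)_{res}\|_1\le C\ep^2\mc E$. With \eqref{U2} and the bound on $g$, this gives
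\[
|I_2|\le C\Lambda(\mc E+\ep\mc E^{1/2}).
\]

\pp{Step 3: the term $I_3$} We use the decomposition \eqref{U3}. By \eqref{star} and \eqref{w2},
\[
\int\rho\,|\omega X_1+\ep X_2|\,|w|\le C\ep N\mc A(w)^{1/2}+C\ep\Lambda\mc E^{1/2}.
\]
Since $|X_0|\le CN(1+\omega/\ep)$, inequality \eqref{w4} gives
\[
\int\Big|\frac\rho R-1\Big|\,|X_0||w|\le CN\big(\ep\,\mc E\,\mc A(w)\big)^{1/2}.
\]
After an integration by parts, the remaining terms are
\begin{align*}
\int X_0\cdot w+\mc A(U,w)={}&\int\Big(\mu\theta\Delta_hu_0+\frac{\ep^2\theta''-i\br\theta}\ep\,u_0\Big)\cdot w_h\\
&+\ep\mu\int\nabla_hV:\nabla_hw+\ep^2\int\partial_3V\cdot\partial_3w+\lambda\int\nabla\cdot U\;\nabla\cdot w.
\end{align*}
By \eqref{ek}, the first integral is at most $C\ep^{3/2}N\|w/d\|_2$. By \eqref{U1} and \eqref{w1}, the whole expression is at most $C\ep N\mc A(w)^{1/2}$ in absolute value.

\pp{Step 4: conclusion} Recall that $N^2\le\Lambda$. For small $\ep$, Young's inequality gives
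\[
\mc E(t)+\frac12\int_0^t\mc A(w)\le\mc E(0)+C\int_0^t\Lambda\,(\mc E+\ep^2).
\]
Since $\Lambda\in L^1(\R_+)$, Gr\"onwall's lemma proves the upper bound.

\pp{Step 5: optimality} Suppose that $\int_0^T\mc E_{app}=o(\ep^2)$ along a sequence. Then $\rho-\rho_{app}$ and $\rho u-\rho_{app}u_{app}$ are $o(\ep)$ in $L^1_{loc}((0,T)\times\Omega)$. On compact subsets of $\Omega$ the profile $\theta$ is exponentially small, and $\nabla_h\cdot(\rho_{app}u_0)=0$. The mass equation therefore gives $\ep\beta\partial_tQ=o(\ep)$ in distributions. So $Q$ is stationary on $(0,T)$. Multiplying \eqref{QG} by $Q$ yields $\mu\|\Delta_hQ\|_2^2+\kappa\|\nabla_hQ\|_2^2=0$. Hence $Q_{in}=0$.
\end{proof}

\subsection{Ill-prepared data}

\begin{theorem}\label{th:ill}
Let $\gamma\ge3/2$, and let $(\rho^\ep,u^\ep)$ be global finite-energy weak solutions with initial energy at most $E_0$. Suppose that, in distributions,
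\[
\ep^{-1}(\rho_{in}^\ep-\br)\to r_{in},\qquad\rho_{in}^\ep u_{in}^\ep\to m_{in}.
\]
Let $Q$ solve \eqref{QG}, with the datum $Q_{in}\in H^1(\R^2)$ given by
\[
\av\beta Q_{in}-\av\br\Delta_hQ_{in}=\av{r_{in}-\nabla_h^\perp\cdot m_{in,h}}.
\]
Then $u^\ep\wto(\nabla_h^\perp Q,0)$ weakly in $L^2((0,T)\times\Omega)$ for every $T>0$, and $\ep^{-1}(\rho^\ep-\br)\to\beta Q$ in distributions.
\end{theorem}

By \eqref{coer}, the assumption on the data always holds along a subsequence, and $r_{in},m_{in}\in L^2$.

\begin{proof}
We fix $T$ and drop the index $\ep$. Set $m=\rho u$, $r=(\rho-\br)/\ep$ and $q=r/\beta$. The system becomes
\begin{equation}\label{wave}
\begin{gathered}
\ep\partial_tr+\nabla\cdot m=0,\\
\ep\partial_tm+e_3\times m+\br\nabla q=-\ep\big(\nabla\cdot(m\otimes u)+\ep^{-2}\nabla\Pi(\rho,\br)+\mc Lu\big)=:\ep\nabla\cdot\mathbb T,
\end{gathered}
\end{equation}
where $\mathbb T$ is bounded in $L^2_t(L^1+L^2)$.

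\pp{Step 1: constraints on the limit} The essential parts of $r$ and $m$ are bounded in $L^\infty_tL^2$, and their residual parts are $O(\ep)$ in $L^\infty_tL^1$. By \eqref{energy} and \eqref{w2}, $u$ is bounded in $L^2_tL^2$. By \eqref{res} and \eqref{w1},
\begin{equation}\label{mu}
\|m-\br u\|_{L^2_tL^1}\le C\ep.
\end{equation}
Along a subsequence, let $(\tilde Q,\tilde u)$ be the weak limit of $(q,u)$. It belongs to $L^\infty_tL^2$, with $\nabla_h\tilde u\in L^2_tL^2$ and $\tilde u_3\in L^2_tH^1_0$. By \eqref{wave}, $e_3\times\tilde u+\nabla\tilde Q=0$ and $\nabla\cdot(\br\tilde u)=0$. So $\tilde Q$ does not depend on $x_3$, and $\tilde u=(\nabla_h^\perp\tilde Q,0)$. By uniqueness, it suffices to show that $\tilde Q$ solves \eqref{QG} with datum $Q_{in}$.

\pp{Step 2: test functions with boundary layers} Let $\phi\in C_c^\infty(\R^2)$ and $\psi_0=\nabla_h^\perp\phi$. Let $\theta^*$ be the complex conjugate of $\theta$, and let $g_0\in C_c^\infty((0,1))$ be real with $\av{\br g_0}=1$. Define
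\[
h=1-\theta^*+\av{\br\theta^*}g_0,\qquad\psi_h=h\psi_0,\qquad\br\psi_3=-\int_0^{x_3}\br\,\nabla_h\cdot\psi_h\,dx_3'.
\]
Since $\av{\br(h-1)}=0$, the field $\psi$ vanishes on $\partial\Omega$. It satisfies $\nabla\cdot(\br\psi)=0$ and
\begin{gather*}
|\psi-(\psi_0,0)|+|\nabla_h(\psi-(\psi_0,0))|+|\partial_3\psi_3|\le C(\omega+\ep),\\
|\partial_3\psi_h|\le C(\omega/\ep+\ep),\qquad|\nabla\cdot\psi|\le C\ep.
\end{gather*}

Test \eqref{wave} against $(\phi,\psi)/\ep$ and add the two equations. The term $\br\nabla q$ disappears. The part of the Coriolis term containing $\psi_0$ cancels the flux in the mass equation. The rest of the Coriolis term and the vertical diffusion of $u_h$ contribute to the right-hand side
\[
\frac1\ep\int m_h\cdot i(h-1)\psi_0+\ep\int u_h\cdot h''\psi_0.
\]
In this expression, the term $-\theta^*$ of $h$ gives
\[
-\frac1\ep\int u_h\cdot(\ep^2\theta''-i\br\theta)^*\psi_0-\frac1\ep\int(\rho-\br)u_h\cdot i\theta^*\psi_0.
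\]
This tends to zero in $L^1(0,T)$, by \eqref{ek} and \eqref{w4}. The term $\av{\br\theta^*}g_0$ gives $\kappa\int g_0m_h\cdot(i-1)\psi_0+o(1)$. In the convective term we may replace $\psi$ by $(\psi_0,0)$, by \eqref{w2} and \eqref{w3}. The terms containing $\nabla\cdot\psi$ or $\ep\partial_3\psi_3$ tend to zero. Altogether, up to $o(1)$ in $L^1(0,T)$,
\begin{equation}\label{slow}
\frac d{dt}\int(m\cdot\psi+r\phi)=\int(\rho u_h\otimes u_h-\mu\nabla_hu_h):\nabla_h\psi_0+\kappa\int g_0\,m_h\cdot(i-1)\psi_0.
\end{equation}
The last term converges weakly to $-\kappa\int_{\R^2}\nabla_h\tilde Q\cdot\nabla_h\phi$, which is the Ekman damping.

Let $\xi=\av{r-\nabla_h^\perp\cdot m_h}$. Then $\int(m\cdot\psi+r\phi)=\int_{\R^2}\xi\phi+o(1)$, uniformly in time and including $t=0$. The right-hand side of \eqref{slow} is bounded in $L^1(0,T)$, so
\begin{equation}\label{PV}
\int_{\R^2}\xi\phi\to\int_{\R^2}\big(\av\beta\tilde Q-\av\br\Delta_h\tilde Q\big)\phi\qquad\text{strongly in }L^2(0,T).
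\end{equation}
The convective term in \eqref{slow} is bounded in $L^\infty(0,T)$. The limit of \eqref{slow} is therefore the weak form of \eqref{QG}, with datum $Q_{in}$, provided that
\begin{equation}\label{conv}
\int_\Omega\rho u_h\otimes u_h:\nabla_h\psi_0\to\av\br\int_{\R^2}\nabla_h^\perp\tilde Q\otimes\nabla_h^\perp\tilde Q:\nabla_h\psi_0\qquad\text{in }\mc D'(0,T).
\end{equation}

\pp{Step 3: regularization} Let $J_h$ be a horizontal mollifier at a fixed scale $\delta$. Put $\ell=\ep^{3/5}$ and $\alpha=1-2\ell$. With $\eta\in C_c^\infty((-1,1))$ nonnegative and of integral one, define
\[
Jf(x_h,x_3)=\int(J_hf)(x_h,\ell+\alpha x_3+\ell y)\,\eta(y)\,dy.
\]
This operator uses only interior values of $f$, and $\partial_3J=\alpha J\partial_3$. It is uniformly bounded on $L^2$, and maps $L^1$ to $L^2$ with norm $C_\delta\ell^{-1/2}$. A vertical derivative costs a further factor $\ell^{-1}$.

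Set $v=J(m/\br)$ and $p=Jq$. These functions and their horizontal derivatives are bounded in $L^\infty_tL^2$. Below, $o(1)$ denotes a function which tends to zero in $L^2_tL^2$ together with its horizontal derivatives, for fixed $\delta$.

By \eqref{mu} and $\ell\|\partial_3u\|_{L^2_tL^2}\le C\ep^{1/10}$, we have $\limsup_\ep\|v-u\|_{L^2_tL^2}\le C\delta$. In view of \eqref{w2}, we may replace $\rho u_h\otimes u_h$ by $\br v_h\otimes v_h$ in \eqref{conv}, at the cost of an error $O(\delta)$.

Since $\ep\ell^{-3/2}=\ep^{1/10}$, the second equation of \eqref{wave} gives
\begin{equation}\label{reg}
\ep\partial_tv_h+v_h^\perp+\nabla_hp=o(1),\qquad\ep\partial_tv_3+\alpha^{-1}\partial_3p=o(1).
\end{equation}
The functions $\br$ and $\beta$ are Lipschitz, so $Jm=\br v+o(1)$ and $Jr=\beta p+o(1)$. Put $\varpi=\nabla_h^\perp\cdot v_h$ and $\zeta=\br\varpi-Jr$. From \eqref{reg} and the mass equation,
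\[
\ep\partial_t\varpi+\nabla_h\cdot v_h=o(1),\qquad\ep\partial_t\zeta=\alpha^{-1}\partial_3Jm_3+o(1).
\]
The traces of $Jm_3$ on the walls are $O_\delta(\ell^{1/2}+\ep/\ell)$ in $L^2_tL^2(\R^2)$. This follows from \eqref{mu} and the bound on $u_3$ in $L^2_tH^1_0$. Hence the function $Z=\int_0^{x_3}(\zeta-\av\zeta)\,dx_3'$, which vanishes on the walls, satisfies
\begin{equation}\label{Z}
\ep\partial_tZ=\br v_3+o(1).
\end{equation}

\pp{Step 4: compensated compactness} Fix $\tau\in C_c^\infty((0,T))$. We write $f\equiv f'$ if $\int_0^T\!\int_\Omega\tau\,(f-f')\cdot\psi_0\to0$. Horizontal gradients are equivalent to zero, and so is $\ep\partial_t$ of any quantity bounded in $L^1$. The equations for $v_h$ and $\varpi$ give
\begin{align*}
\br\,\nabla_h\cdot(v_h\otimes v_h)&\equiv\br\big(\varpi v_h^\perp+v_h\nabla_h\cdot v_h\big)\equiv\br\big(\varpi v_h^\perp-v_h\,\ep\partial_t\varpi\big)\\
&\equiv\br\varpi\big(v_h^\perp+\ep\partial_tv_h\big)\equiv-\br\varpi\nabla_hp\equiv-\zeta\nabla_hp.
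\end{align*}
The last step uses that $\beta p\nabla_hp$ is a horizontal gradient. Next, $\zeta=\av\zeta+\partial_3Z$. By \eqref{reg} and \eqref{Z},
\[
-\partial_3Z\,\nabla_hp\equiv Z\nabla_h\partial_3p\equiv-\alpha Z\,\ep\partial_t\nabla_hv_3\equiv\alpha\br v_3\nabla_hv_3\equiv0.
\]
We have shown that
\[
\br\,\nabla_h\cdot(v_h\otimes v_h)\equiv-\av\zeta\nabla_hp.
\]

Let $Q_\delta=J_h\tilde Q$. For any $f$, the mean $\av{Jf}$ is the vertical integral of $J_hf$ against a bounded weight, equal to $1/\alpha$ on $(2\ell,1-2\ell)$. The bounds of Step 1 therefore give $\av\zeta=-J_h\xi+o(1)$. Apply \eqref{PV} to translates of the mollifier and use dominated convergence. We find
\[
\av\zeta\to\av\br\Delta_hQ_\delta-\av\beta Q_\delta\qquad\text{strongly in }L^2_{loc}.
\]
Since $\nabla_hp\wto\nabla_hQ_\delta$, we conclude that
\[
\br\,\nabla_h\cdot(v_h\otimes v_h)\equiv-\av\br\Delta_hQ_\delta\nabla_hQ_\delta\equiv\av\br\,\nabla_h\cdot\big(\nabla_h^\perp Q_\delta\otimes\nabla_h^\perp Q_\delta\big).
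\]
Letting $\delta\to0$ proves \eqref{conv}, and with it the theorem.
\end{proof}

\end{document}
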